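\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\B}{\mathcal B}
\newcommand{\Sch}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbB}{\mathbb B}
\newcommand{\cc}{\mathfrak c}
\newcommand{\e}{\varepsilon}
\newcommand{\rest}{{\restriction}}
\DeclareMathOperator{\Null}{Null}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\title{Maharam algebras that add no random reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Farah and Zapletal, a definable ccc forcing $P_I$ that adds no Cohen real is given by a Maharam submeasure. We show that this alternative cannot be narrowed down to random reals, or to any list of fewer than continuum many forcings. In particular there is, in ZFC, a Suslin ccc forcing that adds a real but adds neither a Cohen real nor a random real. This answers a question of Prikry.
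\end{abstract}

Von Neumann's problem in the Scottish Book asks whether the countable chain condition and weak distributivity characterize measure algebras. Maharam \cite{Mah} placed the algebras with a continuous submeasure between the hypothesis and the conclusion. In the definable case Farah and Zapletal showed that the hypothesis does lead to such a submeasure.

\begin{fact}[\cite{FZ}]\label{F.FZ}
Let $I$ be a ccc $\sigma$-ideal on $2^\omega$ which is analytic on $G_\delta$. The poset $P_I$ of $I$-positive Borel sets is weakly distributive exactly when $I$ is the null ideal of a Maharam submeasure.
\end{fact}

Together with a theorem of Shelah \cite{Sh} this is a dichotomy: either some condition of $P_I$ adds a Cohen real, or $P_I$ comes from a Maharam submeasure. The definability assumption is by now well understood. It can be dropped under the P-ideal dichotomy (Balcar, Jech and Paz\'ak \cite{BJP}, Veli\v ckovi\'c \cite{Ve}), and in ZFC it can be traded for the $\sigma$-finite chain condition (Todorcevic \cite{To}). As for the conclusion, Talagrand \cite{Ta} proved that the submeasure cannot be replaced by a measure.

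This leaves the strengthening which would make the dichotomy symmetric: does every such $P_I$ add a Cohen real or a random real? Prikry asked whether it is consistent that \emph{all} nontrivial ccc forcings do so (see \cite{Ve}), and Shelah \cite{Sh} expected random forcing to be characteristic among the weakly distributive Suslin ccc forcings. Atomless Maharam algebras do resemble the random algebra in adding splitting reals \cite{BJP,Ve} and in having products that add Cohen reals \cite{FV}. Talagrand's theorem does not decide the question, because it concerns the whole algebra, while a random real may live in a small subalgebra.

We show that the strengthening is false, and that it stays false when the random algebra is replaced by any other Maharam algebra on $2^\omega$. Call Maharam submeasures $\phi$ and $\chi$ on $2^\omega$ \emph{hereditarily singular} if the following holds. Whenever $f,g\colon 2^\omega\to2^\omega$ are Borel, the fibers of $f$ are $\phi$-null and the fibers of $g$ are $\chi$-null, there is a Borel set $S$ with
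\[
\phi\bigl(f^{-1}(2^\omega\setminus S)\bigr)=0=\chi\bigl(g^{-1}(S)\bigr).
\]

\begin{theorem}\label{main}
Let $\psi$ be a diffuse Maharam submeasure on $2^\omega$. There are nonzero, diffuse, translation invariant Maharam submeasures $\nu^\rho$ on $2^\omega$, one for each real $\rho\geq16$, which are hereditarily singular to $\psi$ and to one another.
\end{theorem}

Taking Lebesgue measure for $\psi$ answers Prikry's question.

\begin{corollary}\label{C.Prikry}
There is a translation invariant ccc $\sigma$-ideal $I$ on $2^\omega$, analytic on $G_\delta$, such that the Suslin ccc forcing $P_I$ adds a new real, and no condition of $P_I$ adds a Cohen real or a random real.
\end{corollary}

The whole family shows that no short list can serve as the second alternative of the dichotomy.

\begin{corollary}\label{C.basis}
Let $\mathcal K$ be a family of fewer than $\cc$ atomless ccc complete Boolean algebras. The ideal $I$ of Corollary~\ref{C.Prikry} can be chosen so that no nonzero principal ideal of a member of $\mathcal K$ embeds regularly into a principal ideal of $\mathrm{Borel}/I$.
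\end{corollary}

The bound $\cc$ is optimal, since there are only $\cc$ Maharam submeasures on $2^\omega$.

The construction in \S\ref{S.construction} is a variant of Talagrand's. Thin sets are due to Roberts \cite{Ro}. Their relative version and the method of proving exhaustivity are due to Farah \cite{Fa}. The hierarchy of levels, the slowly varying weights and the averaging over windows come from \cite{Ta}. Perovi\'c and Veli\v ckovi\'c \cite{PV} were the first to measure the index sets of thin sets by Schreier-type norms. We give full proofs, so Talagrand's theorem is not assumed. The new ingredients are the lower estimates of \S\ref{S.lower}, and the argument of \S\ref{S.proof} which applies them inside an arbitrary subalgebra.

\subsubsection*{Terminology}
We write $T=2^\omega$. For $s\in2^{\leq\omega}$, $[s]$ is the set of points extending $s$. The algebra $\B_n$ consists of the sets depending only on the coordinates below $n$, and $\B_\omega$ is the clopen algebra. For $X\subseteq T$ and $n\leq\omega$ put $[X]_n=\bigcup_{x\in X}[x\rest n]$. An ideal $I$ is \emph{analytic on $G_\delta$} if, for each $G_\delta$ subset of $T\times T$, the vertical sections lying in $I$ are indexed by an analytic set.

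A \emph{submeasure} is a monotone subadditive function from an algebra of sets to $[0,\infty)$ which vanishes at $\emptyset$. It is \emph{exhaustive} if it tends to zero along each disjoint sequence. A \emph{Maharam submeasure on $T$} is a submeasure $\phi$ on the Borel sets which tends to zero along each decreasing sequence with empty intersection. It is \emph{diffuse} if singletons are null. We put $\bbB_\phi=\mathrm{Borel}/\Null(\phi)$.

We use the following standard facts (see \cite[\S393]{Fr} and \cite{Ro}). A Maharam submeasure $\phi$ is exhaustive and countably subadditive, and $\phi(X_n\triangle X)\to0$ whenever $X_n\to X$ pointwise. Every Borel set can be approximated in $\phi$ by clopen sets, and from within by compact sets. The algebra $\bbB_\phi$ is complete, ccc and weakly distributive, and it is atomless if $\phi$ is diffuse. Every exhaustive submeasure on $\B_\omega$ extends uniquely to a Maharam submeasure on $T$.

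For $s\in2^m$ let $\pi_s\colon T\to[s]$ overwrite the first $m$ coordinates by $s$, and put
\[
X_s=\pi_s^{-1}(X),\qquad \phi(X\mid m)=\min_{s\in2^m}\phi(X_s).
\]
Then $X\cap[s]\subseteq X_s$, and $X\in\B_n$ implies $X_s\in\B_n$. If $n\geq|s|$ and $t\in2^n$, then $(X_s)_t=X_{t'}$ for some $t'\in2^n$. Hence
\begin{equation}\label{E.section}
\phi(X_s\mid n)\geq\phi(X\mid n)\qquad(n\geq|s|).
\end{equation}
For a finite $J\subseteq\omega$, a set $X$ is \emph{$(J,\phi)$-thin} if for all $m<n$ in $J$ there is $H\in\B_n$, disjoint from $X$, with $\phi(H\mid m)>1/16$. It is enough to check this for consecutive elements of $J$.

\section{The submeasures}\label{S.construction}

Fix $\psi$ as in Theorem~\ref{main}. It enters the construction only through a notion of depth for finite subsets of $\omega$.

Let $\Sch$ consist of the finite sets $M\subseteq\omega$ such that either $|M|\leq1$, or there are pairwise disjoint $D_m\in\B_m$ $(m\in M)$ with $\psi(D_m)\geq2^{-\min M}$. This family is closed under subsets. Since each $\B_m$ is finite and $\psi$ is exhaustive, K\"onig's lemma shows that no infinite set has all its finite subsets in $\Sch$.

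A set $M=\{m_1<\dots<m_t\}$ cuts $\omega$ into the \emph{$M$-intervals} $[0,m_1)$, $[m_1,m_2),\dots,[m_t,\omega)$. Let $\Sch_0$ consist of the sets with at most one element. Put a finite set $J$ into $\Sch_{q+1}$ if there is $M\in\Sch$ such that $J\cap K\in\Sch_q$ for every $M$-interval $K$. The families $\Sch_q$ increase with $q$ and are closed under subsets. The \emph{depth} $d(J)$ is the least $q$ with $J\in\Sch_q$.

\begin{lemma}\label{L.depth}
\begin{enumerate}
\item[(a)] The depth is monotone and is at most $1$ on $\Sch$. Adding a new least or greatest element raises it by at most $1$. In particular $d(J)\leq|J|-1$ for $J\neq\emptyset$.
\item[(b)] For all finite $J$ and $M$, some $M$-interval $K$ has $d(J\cap K)\geq d(J)-d(M)-1$. In particular, for every $m$, one of $J\cap[0,m)$ and $J\cap[m,\omega)$ has depth at least $d(J)-1$.
\item[(c)] If $A\subseteq\omega$ is infinite, then $d(A\cap n)\to\infty$.
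\end{enumerate}
\end{lemma}

\begin{proof}
For (a), a member of $\Sch$ cuts itself into sets with at most one element, and a new endpoint can be cut off by a singleton.

For (b), we show by induction on $p$ that if $M\in\Sch_p$ and $J\cap K\in\Sch_q$ for all $M$-intervals $K$, then $J\in\Sch_{p+q+1}$. This is clear for $p=0$. Let $L\in\Sch$ witness $M\in\Sch_{p+1}$, and let $K$ be an $L$-interval. The set $M\cap K\in\Sch_p$ cuts $J\cap K$ into parts, each of which lies in one $M$-interval. So $J\cap K\in\Sch_{p+q+1}$, and $L$ witnesses $J\in\Sch_{p+q+2}$.

For (c), we show by induction on $q$ that no infinite set has all its finite subsets in $\Sch_q$. This is clear for $q=0$. Suppose that $A$ is infinite and $M_n\in\Sch$ witnesses $A\cap n\in\Sch_{q+1}$ for each $n$. A subsequence of $(M_n)$ converges pointwise to a set $M$. All finite subsets of $M$ are in $\Sch$, so $M$ is finite. A finite subset of $A$ lying above $M$ is contained in $A\cap n$ and in a single $M_n$-interval for a suitable $n$, so it belongs to $\Sch_q$. This contradicts the inductive hypothesis.
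\end{proof}

Now fix $\rho\geq16$. For $k\geq1$ and finite $J\subseteq\omega$ put
\[
w_k(J)=\max\bigl\{2^{-k},\,2^{-d(J)/\rho^k}\bigr\}.
\]
For $e\geq0$ we have
\begin{equation}\label{E.weight}
d(J')\geq d(J)-e\quad\Longrightarrow\quad w_k(J')\leq2^{e/\rho^k}w_k(J).
\end{equation}

For each $p\geq1$ we define submeasures $\phi_{k,p}$ on $\B_\omega$ by recursion on $k=p,p-1,\dots,1$. For $k<p$, a \emph{$p$-piece of level $k$} is a triple $(X,J,k)$ in which $X$ is clopen and $(J,\phi_{k+1,p})$-thin. Its \emph{weight} is $w_k(J)$. A \emph{family} $F$ is a finite list of $p$-pieces, with repetitions allowed. We write $w(F)$ for its total weight and $\bigcup F$ for the union of its sets. Let
\[
\phi_{k,p}(Y)=\inf\Bigl(\{1\}\cup\bigl\{w(F):Y\subseteq\textstyle\bigcup F\text{ and all levels in $F$ are}\geq k\bigr\}\Bigr).
\]
Thus $\phi_{p,p}$ equals $1$ on nonempty sets, and $\phi_{1,p}\leq\phi_{k,p}$. By downward induction on $k$, each $\phi_{k,p}$ is translation invariant.

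Let $a\leq b\leq\omega$ with $a$ finite, and let $s\in2^a$. The \emph{localization} of $(X,J,k)$ to $[a,b)$ at $s$ is
\[
\bigl(([X]_b)_s,\ J\cap[a,b),\ k\bigr).
\]
It is again a $p$-piece. Indeed, if $m<n$ lie in $J\cap[a,b)$ and $H\in\B_n$ is a witness for $X$, then $H$ misses $[X]_b$, and $H_s$ is a witness for $([X]_b)_s$ by \eqref{E.section}. The weight of the localization does not depend on $s$. Families are localized member by member.

\begin{lemma}\label{L.avoid}
Let $[a_i,b_i)$, $i\leq t$, list the $M$-intervals of a finite set $M$ from left to right. Let $F_i$ be families and $H_i\in\B_{b_i}$. Suppose that for each $i$ and each $s\in2^{a_i}$, the localization of $F_i$ to $[a_i,b_i)$ at $s$ does not cover $(H_i)_s$. Then the families $F_i$ together do not cover $\bigcap_iH_i$.
\end{lemma}

\begin{proof}
Start with $s_0=\emptyset$. Given $s_i\in2^{a_i}$, choose $z\in(H_i)_{s_i}$ not covered by the localization of $F_i$ at $s_i$, and let $s_{i+1}=\pi_{s_i}(z)\rest b_i$. Then $s_{i+1}$ extends $s_i$ and $[s_{i+1}]\subseteq H_i\setminus\bigcup F_i$. The point $s_{t+1}\in T$ lies in every $H_i$ and is not covered.
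\end{proof}

A \emph{window} is an interval $[m,n)$ with $m<n<\omega$. It splits a family into three parts. A piece $(X,J,k)$ goes to $F^-$ if $d(J\cap[0,m))\geq d(J)-2$. Otherwise it goes to $F^+$ if $d(J\cap[n,\omega))\geq d(J)-2$. The remaining pieces form $F^0$, and are said to be \emph{caught} by the window.

\begin{lemma}\label{L.window}
Localizing $F^-$, $F^0$, $F^+$ to $[0,m)$, $[m,n)$, $[n,\omega)$ respectively multiplies the weight of a piece of level $k$ by at most $4^{1/\rho^k}$. No piece is caught by two disjoint windows.
\end{lemma}

\begin{proof}
If $(X,J,k)$ is caught, then Lemma~\ref{L.depth}(b), used at $m$ and then at $n$, gives $d(J\cap[m,n))\geq d(J)-2$. So the first assertion follows from \eqref{E.weight}. If the piece were also caught by $[m',n')$ with $n\leq m'$, then both $J\cap[0,n)$ and $J\cap[n,\omega)$ would have depth less than $d(J)-2$. This contradicts Lemma~\ref{L.depth}(b).
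\end{proof}

\begin{lemma}\label{L.nocover}
A family of weight at most $1/4$ does not cover $T$.
\end{lemma}

\begin{proof}
Put $\gamma(F)=\prod_{(X,J,k)\in F}4^{1/\rho^k}$. If $w(F)\leq1/4$, then $F$ has at most $2^k$ members of level $k$, so $\gamma(F)\leq4^{\sum_k(2/\rho)^k}\leq4^{1/7}<2$. It therefore suffices to prove, by induction on the number of members, that a family with $\gamma(F)w(F)\leq1/2$ does not cover $T$. This is clear for the empty family.

Let $(X,J,k)$ be a member of $F$ of least level. Since $w_k(J)\leq1/2$, we have $|J|-1\geq d(J)\geq\rho^k\geq16^k$. So the consecutive elements of $J$ determine at least $16^k$ disjoint windows. By Lemma~\ref{L.window}, one of them, $[m,n)$, splits the other members of $F$ into $F^-,F^0,F^+$ with $w(F^0)\leq16^{-k}/2$. This is less than $2^{-k}$, so all members of $F^0$ have level greater than $k$.

Choose $H\in\B_n$ disjoint from $X$ with $\phi_{k+1,p}(H\mid m)>1/16$. The localization of $F^0$ to $[m,n)$ at any $s\in2^m$ has weight at most $4^{1/16}/32<1/16$, so it does not cover $H_s$.

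The localizations of $F^-$ to $[0,m)$ and of $F^+$ to $[n,\omega)$ have weight at most $4^{1/\rho^k}w(F)$, and their values of $\gamma$ are at most $4^{-1/\rho^k}\gamma(F)$. By the inductive hypothesis they do not cover $T$. Lemma~\ref{L.avoid} now gives a point of $H$ not covered by $F^-$, $F^0$ or $F^+$. This point is also outside $X$.
\end{proof}

Fix a nonprincipal ultrafilter $\U$ on $\omega$; ``almost all $p$'' refers to $\U$. On clopen sets put
\[
\nu_k=\lim_{p\to\U}\phi_{k,p},\qquad \nu=\nu^\rho=\nu_1 .
\]

\begin{lemma}\label{L.basic}
\begin{enumerate}
\item[(a)] $\nu$ is translation invariant, $\nu\leq\nu_k$, and $\nu(T)\geq1/4$.
\item[(b)] If a clopen set $X$ is $(J,\nu_{k+1})$-thin, in particular if it is $(J,\nu)$-thin, then $\nu(X)\leq w_k(J)$.
\item[(c)] $\nu(X_s)\leq2^m\nu(X)$ for all $s\in2^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause (a) follows from the construction and Lemma~\ref{L.nocover}. In (b), thinness is expressed by finitely many strict inequalities, so $(X,J,k)$ is a $p$-piece for almost all $p$. For (c), localize a cover of $X$ to $[m,\omega)$ at $s$. The result covers $X_s$, and each depth drops by at most $m$. Now use \eqref{E.weight}.
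\end{proof}

The next lemma is the main step towards exhaustivity.

\begin{lemma}\label{L.cover}
Let $U$ be an open set which does not depend on the first $m$ coordinates, and suppose that $\nu_k(X)\leq1/16$ for all clopen $X\subseteq U$. Then $U$ is covered by sets $C_r\in\B_r$ $(r\in\omega)$ which do not depend on the first $m$ coordinates and satisfy $\sum_r\nu_k(C_r)\leq1/8$.
\end{lemma}

\begin{proof}
Fix $n\geq m$, and let $X$ be the union of the sets $[u]\subseteq U$ with $u\in2^n$. For almost all $p$, the set $X$ is covered by a family $F$ of $p$-pieces of levels at least $k$ with $w(F)<1/12$.

Consider the members of $F$ with $d(J\cap[0,m))\geq d(J)-1$. Their localization to $[0,m)$ has weight less than $1/4$, so by Lemma~\ref{L.nocover} they all miss some $[s]$ with $s\in2^m$. Let $G$ be the localization of the other members to $[m,\omega)$ at $s$. Then $G$ covers $X_s=X$, and its sets do not depend on the first $m$ coordinates. By Lemma~\ref{L.depth}(b) and \eqref{E.weight}, $w(G)\leq2^{1/16}/12$. Hence any localizations of members of $G$ which lower each depth by at most $1$ have total weight at most $2^{1/8}/12<1/8$.

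Define the \emph{median} of $(Y,J,l)\in G$ as the least $r$ with $d(J\cap[0,r))\geq d(J)-1$. Let $C_r^{n,p}\in\B_r$ be the union of the sets $[Y]_r$ over the members with median $r$. These sets do not depend on the first $m$ coordinates. Localizing each member to $[0,r)$, where $r$ is its median, gives
\begin{equation}\label{E.sum}
\sum_r\phi_{k,p}(C_r^{n,p})\leq1/8 .
\end{equation}
Moreover,
\begin{equation}\label{E.cover}
[u]\subseteq\bigcup_{r\leq j}C_r^{n,p}\qquad\text{whenever }j\leq n,\ u\in2^j\text{ and }[u]\subseteq U.
\end{equation}
Otherwise $[u]$ is disjoint from this union, so it is covered by the members of $G$ with median greater than $j$. These satisfy $d(J\cap[j,\omega))\geq d(J)-1$. Their localization to $[j,\omega)$ at $u$ covers $T$ and has weight less than $1/8$, contradicting Lemma~\ref{L.nocover}.

Since $\B_r$ is finite, we can put $C_r=\lim_{n\to\U}\lim_{p\to\U}C_r^{n,p}$. For each $R$ there is $n\geq R$ such that, for almost all $p$, we have $C_r=C_r^{n,p}$ for all $r\leq R$. So \eqref{E.sum} and \eqref{E.cover} pass to the limit.
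\end{proof}

\begin{lemma}\label{L.exh}
The submeasure $\nu$ is exhaustive.
\end{lemma}

\begin{proof}
Let $(E_i)$ be a disjoint sequence of clopen sets.

\begin{claim}
For all $k$, $m$ and $\e>0$ there is a clopen set $G$ with $\nu_k(G\mid m)>1/16$ and $\limsup_i\nu(E_i\cap G)\leq\e$.
\end{claim}

\begin{proof}
For each $s\in2^m$ we find a clopen set $H^s$, not depending on the first $m$ coordinates, such that $\nu_k(H^s)>1/16$ and $\limsup_i\nu((E_i)_s\cap H^s)\leq2^{-m}\e$. Then $G=\bigcup_s([s]\cap H^s)$ is as required, because $G_s=H^s$ and $E_i\cap G\subseteq\bigcup_s((E_i)_s\cap H^s)$.

If some finite union of the sets $(E_i)_s$ has $\nu_k>1/16$, let $H^s$ be this union. It misses all later $(E_i)_s$. Otherwise, by compactness, Lemma~\ref{L.cover} applies to $U=\bigcup_i(E_i)_s$. Choose $R$ with $\sum_{r>R}\nu_k(C_r)\leq2^{-m}\e$ and put $H^s=T\setminus\bigcup_{r\leq R}C_r$. Then $\nu_k(H^s)\geq1/4-1/8$. Each compact set $(E_i)_s\cap H^s$ is covered by finitely many $C_r$ with $r>R$, which gives the other inequality.
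\end{proof}

Fix $k$. Using the claim, choose $m_0<m_1<\cdots$ and $G_j\in\B_{m_j}$ $(j\geq1)$ with
\[
\nu_{k+1}(G_j\mid m_{j-1})>1/16,\qquad\limsup_i\nu(E_i\cap G_j)\leq2^{-k-j}.
\]
By Lemma~\ref{L.depth}(c), for large $t$ the set $J=\{m_0,\dots,m_t\}$ has $w_k(J)=2^{-k}$. The complement of $G_1\cup\dots\cup G_t$ is $(J,\nu_{k+1})$-thin, so its submeasure is at most $2^{-k}$. Hence $\limsup_i\nu(E_i)\leq2^{1-k}$, and $k$ was arbitrary.
\end{proof}

From now on $\nu=\nu^\rho$ also denotes the extension to a Maharam submeasure on $T$. It is translation invariant by uniqueness. All singletons therefore have the same submeasure, and by exhaustivity $\nu$ is diffuse. Lemma~\ref{L.basic}(c) extends to Borel sets by the monotone class theorem.

\section{Lower estimates}\label{S.lower}

The submeasure $\nu$ treats sets in successive blocks of coordinates as independent events in one respect: it obeys the second Borel--Cantelli lemma. But the intersections of such sets are far larger than they would be for a measure. We begin with the intersections.

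\begin{lemma}\label{L.meet}
Let $k\geq1$, and let $M=\{m_0<\dots<m_t\}$ satisfy $d(M)\leq2\rho^k$. Suppose that $E_i\in\B_{m_i}$ and $\nu(E_i\mid m_{i-1})>1/16$ for $1\leq i\leq t$. Then
\[
\nu(E_1\cap\dots\cap E_t\mid m_0)\geq2^{-k-5}.
\]
\end{lemma}

\begin{proof}
By \eqref{E.section}, for $s\in2^{m_0}$ the sets $(E_i)_s$ satisfy the same hypotheses. So it is enough to show that $\nu(\bigcap_iE_i)\geq2^{-k-5}$. For almost all $p$ we have $\phi_{1,p}(E_i\mid m_{i-1})>1/16$ for all $i$. Fix such a $p$, and let $F$ be a family of $p$-pieces with $w(F)<2^{-k-5}$. All its members have level greater than $k$.

By Lemma~\ref{L.depth}(b), each member can be assigned to an $M$-interval so that localizing it there lowers its depth by at most $d(M)+1\leq\rho^{k+1}$. By \eqref{E.weight} this at most doubles its weight. So the members assigned to any one interval have localized weight less than $1/16$.

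On $[m_{i-1},m_i)$ they therefore do not cover $(E_i)_s$, for any $s\in2^{m_{i-1}}$. On the first and last intervals they do not cover $T$, by Lemma~\ref{L.nocover}. By Lemma~\ref{L.avoid}, $F$ does not cover $\bigcap_iE_i$.
\end{proof}

\begin{lemma}\label{L.BC}
Suppose that $n_0<n_1<\cdots$, that $Z_j\in\B_{n_j}$ for $j\geq1$, and that $\sum_j\nu(Z_j\mid n_{j-1})=\infty$. Then $\nu$-almost every point lies in infinitely many $Z_j$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{E.union}
\sum_{a<j\leq b}\nu(Z_j\mid n_{j-1})>1\quad\Longrightarrow\quad
\nu\Bigl(\bigcup_{a<j\leq b}Z_j\Bigm| n_a\Bigr)\geq\frac18 .
\end{equation}
As before, by \eqref{E.section} it is enough to bound the submeasure of the union itself. For almost all $p$, the numbers $\delta_j=\phi_{1,p}(Z_j\mid n_{j-1})$, $a<j\leq b$, have sum greater than $1$. Fix such a $p$, and let $F$ be a family of $p$-pieces with $w(F)<1/8$.

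No piece is caught by two of the windows $[n_{j-1},n_j)$. So one of these windows splits $F$ into $F^-,F^0,F^+$ with $w(F^0)<\delta_j/8$. The localizations in Lemma~\ref{L.window} at most double the weights. Hence those of $F^-$ and $F^+$ do not cover $T$, and that of $F^0$ at any $s\in2^{n_{j-1}}$ does not cover $(Z_j)_s$. By Lemma~\ref{L.avoid}, $F$ does not cover $Z_j$. This proves \eqref{E.union}.

Now choose $0=a_0<a_1<\cdots$ so that the hypothesis of \eqref{E.union} holds on each $(a_{l-1},a_l]$. For $l<l'$, the complement of $\bigcup\{Z_j:a_l<j\leq a_{l'}\}$ is then $(J,\nu)$-thin, where $J=\{n_{a_l},n_{a_{l+1}},\dots,n_{a_{l'}}\}$. By Lemmas \ref{L.depth}(c) and \ref{L.basic}(b), its submeasure tends to zero as $l'\to\infty$. So for every $l$, almost every point lies in some $Z_j$ with $j>a_l$.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{S.proof}

To use these estimates we must find, in an arbitrary atomless subalgebra, sets which are large in all sections at once. They are supplied by the halving argument of Hobby and Rice \cite{HR}, which does not need additivity (compare \cite{SS}).

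\begin{lemma}\label{L.halve}
If $\phi_1,\dots,\phi_q$ are diffuse Maharam submeasures on $T$, there is a Borel set $S$ with $\phi_j(S)=\phi_j(T\setminus S)\geq\phi_j(T)/2$ for all $j$.
\end{lemma}

\begin{proof}
By a Borel isomorphism we may work on $[0,1]$. For a unit vector $u\in\mathbb R^{q+1}$, cut $[0,1]$ into consecutive intervals of lengths $u_0^2,\dots,u_q^2$. Let $S(u)$ be the union of those with $u_i>0$. If $u^n\to u$, then $S(u^n)\to S(u)$ pointwise outside a finite set. So each map $u\mapsto\phi_j(S(u))$ is continuous. The Borsuk--Ulam theorem gives $u$ with $\phi_j(S(u))=\phi_j(S(-u))$ for all $j$. The set $S(-u)$ differs from the complement of $S(u)$ by a finite set, and subadditivity gives the inequality.
\end{proof}

Let $\nu=\nu^\rho$, and let $\chi$ be either $\psi$ or $\nu^\sigma$ with $16\leq\sigma<\rho$. Let $f,g\colon T\to T$ be Borel maps with $\nu$-null and $\chi$-null fibers respectively. We must find a Borel set $S$ such that $f^{-1}(T\setminus S)$ is $\nu$-null and $g^{-1}(S)$ is $\chi$-null.

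\begin{claim}
There are integers $0=m_0<m_1<\cdots$, Borel sets $S_i$, and sets $E_i,E_i'\in\B_{m_i}$ $(i\geq1)$ such that:
\begin{enumerate}
\item[(i)] $\nu(E_i\triangle f^{-1}S_i)\leq2^{-i}$ and $\chi(E_i'\triangle g^{-1}S_i)\leq2^{-i}$;
\item[(ii)] $\nu(E_i\mid m_{i-1})>1/16$;
\item[(iii)] if $\chi=\nu^\sigma$, then $\chi(T\setminus E_i'\mid m_{i-1})>1/16$;
\item[(iv)] if $\chi=\psi$, then $\psi(C\setminus E_i')\geq\psi(C)/3$ for all $C\in\B_{m_{i-1}}$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose $m=m_{i-1}$ has been chosen. For $s\in2^m$, the map $S\mapsto\nu((f^{-1}S)_s)$ is a Maharam submeasure of total mass at least $1/4$. It is diffuse by Lemma~\ref{L.basic}(c). To these submeasures add the maps $S\mapsto\chi((g^{-1}S)_s)$ for $s\in2^m$ if $\chi=\nu^\sigma$, and the maps $S\mapsto\psi(C\cap g^{-1}S)$ for $C\in\B_m$ if $\chi=\psi$.

Let $S_i$ halve all of them, as in Lemma~\ref{L.halve}. Then (ii)--(iv) hold for $f^{-1}S_i$ and $g^{-1}S_i$ in place of $E_i$ and $E_i'$, with lower bounds at least $1/8$ in (ii) and (iii) and $\psi(C)/2$ in (iv). By Lemma~\ref{L.basic}(c) and the finiteness of $\B_m$, all sufficiently close clopen approximations $E_i,E_i'$ satisfy (i)--(iv). Choose $m_i>m$ so that both lie in $\B_{m_i}$.
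\end{proof}

We shall choose integers $0=a_0<a_1<\cdots$. Given these, put
\[
M_j=\{m_i:a_{j-1}\leq i\leq a_j\},\qquad
Z_j=\bigcap_{a_{j-1}<i\leq a_j}E_i,\qquad
Z_j'=\bigcap_{a_{j-1}<i\leq a_j}E_i' .
\]
It is enough to arrange that
\begin{equation}\label{E.goal}
\sum_j\nu(Z_j\mid m_{a_{j-1}})=\infty\qquad\text{and}\qquad\sum_j\chi(Z_j')<\infty .
\end{equation}
Indeed, let $S=\limsup_j\bigcap_{a_{j-1}<i\leq a_j}S_i$. By (i), $f^{-1}S$ differs from $\limsup_jZ_j$ by a $\nu$-null set, so its complement is $\nu$-null by Lemma~\ref{L.BC}. Likewise $g^{-1}S$ differs from $\limsup_jZ_j'$ by a $\chi$-null set, so it is $\chi$-null by countable subadditivity.

\medskip\noindent\emph{Case 1: $\chi=\psi$.}
Suppose $a=a_{j-1}$ has been chosen. For $i>a$ put $C_i=E_{a+1}'\cap\dots\cap E_i'$, and for $i\geq a+2$ put $D_i=C_{i-1}\setminus E_i'$. The sets $D_i\in\B_{m_i}$ are disjoint, and $\psi(D_i)\geq\psi(C_{i-1})/3$ by (iv). So $\psi(C_i)\to0$. Let $a_j$ be the least $i>a$ with $\psi(C_i)<3\cdot2^{-m_a}$. Since $Z_j'=C_{a_j}$ and $m_a\geq j-1$, the second series in \eqref{E.goal} converges.

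For $a+2\leq i\leq a_j$ we have $\psi(D_i)\geq2^{-m_a}$. These sets witness that $\{m_i:a+2\leq i\leq a_j\}\in\Sch$. By Lemma~\ref{L.depth}(a), $d(M_j)\leq3$. Lemma~\ref{L.meet} with $k=1$ shows that every term of the first series is at least $2^{-6}$.

\medskip\noindent\emph{Case 2: $\chi=\nu^\sigma$.}
Note that $\nu$ and $\chi$ are built from the same depth function. Put $k_j=\lceil\log_2(j+1)\rceil$. Using Lemma~\ref{L.depth}(c), let $a_j$ be least such that $d(M_j)\geq\rho^{k_j}$. Then $d(M_j)<\rho^{k_j}+1$, so Lemma~\ref{L.meet} gives
\[
\nu(Z_j\mid m_{a_{j-1}})\geq2^{-k_j-5}\geq\frac1{64(j+1)} .
\]
Hence the first series diverges.

Choose $\beta>1$ with $\sigma^\beta<\rho$, and put $l_j=\lceil\beta k_j\rceil$. For all large $j$,
\[
d(M_j)/\sigma^{l_j}\geq\sigma^{-1}(\rho/\sigma^\beta)^{k_j}\geq l_j .
\]
By (iii), $Z_j'$ is $(M_j,\chi)$-thin. Lemma~\ref{L.basic}(b), applied to $\nu^\sigma$ at level $l_j$, gives $\chi(Z_j')\leq2^{-l_j}\leq(j+1)^{-\beta}$ for all large $j$. So the second series converges. This completes the proof of Theorem~\ref{main}.\qed

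\medskip
The corollaries follow from the algebraic form of hereditary singularity.

\begin{lemma}\label{L.algebra}
Let $\phi$ and $\chi$ be diffuse, hereditarily singular Maharam submeasures on $T$, and let $b\in\bbB_\phi$ and $c\in\bbB_\chi$ be nonzero. No atomless complete Boolean algebra embeds regularly into both $\bbB_\phi\rest b$ and $\bbB_\chi\rest c$.
\end{lemma}

\begin{proof}
Suppose $\bbA$ does. It inherits a strictly positive continuous submeasure from $\phi$. Since $\bbA$ is atomless, for each $n$ it has a countable maximal antichain of elements of submeasure less than $2^{-n}$. List the members of all these antichains as $(e_i)_{i\in\omega}$.

Let the Borel sets $B$ and $B_i\subseteq B$ represent $b$ and the images of the $e_i$ in $\bbB_\phi$. Define $f$ on $B$ by letting $f(x)(i)=1$ if and only if $x\in B_i$, and let $f$ be the identity off $B$. Define $g$ in the same way from a representative $C$ of $c$.

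The maps $S\mapsto B\cap f^{-1}S$ and $S\mapsto C\cap g^{-1}S$ induce the same $\sigma$-homomorphism $h$ from the Borel sets to $\bbA$, since they do so on clopen sets. Each $h(\{y\})$ is below or disjoint from every $e_i$. So it lies below a member of each antichain, and is therefore zero. Thus $f$ and $g$ have null fibers. Hereditary singularity now gives $S$ with $h(T\setminus S)=0=h(S)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.Prikry}]
Let $\psi$ be Lebesgue measure and $I=\Null(\nu^\rho)$, for any $\rho\geq16$. By the monotone class theorem, the submeasure of the vertical sections of a Borel subset of $T\times T$ is a Borel function. So $I$ is analytic on $G_\delta$. The positive compact sets form a dense subposet of $P_I$ with Borel order and incompatibility relations, so the forcing is Suslin ccc.

The generic point is new because $\nu^\rho$ is diffuse. No Cohen real is added because $P_I$ is weakly distributive. A random real would generate, below some condition, a regular copy of a principal ideal of the Lebesgue measure algebra. This is excluded by Lemma~\ref{L.algebra}.
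\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.basis}]
Keep the same $\psi$, and fix $\bbA\in\mathcal K$. Call $\rho$ \emph{bad} for $\bbA$ if for some nonzero $a_\rho\in\bbA$ the algebra $\bbA\rest a_\rho$ embeds regularly into a principal ideal of $\bbB_{\nu^\rho}$. If $\rho\neq\sigma$ are bad, then $a_\rho\wedge a_\sigma=0$, since otherwise $\bbA\rest(a_\rho\wedge a_\sigma)$ would contradict Lemma~\ref{L.algebra}. By the ccc, only countably many $\rho$ are bad for $\bbA$. So some $\rho\geq16$ is bad for no member of $\mathcal K$, and $I=\Null(\nu^\rho)$ is as required.
\end{proof}

\section{Concluding remarks}

Perovi\'c and Veli\v ckovi\'c \cite{PV} used exhaustivity ranks, which are countable ordinals, to obtain uncountably many nonisomorphic separable atomless Maharam algebras. Theorem~\ref{main} gives the exact number.

\begin{corollary}
There are exactly $\cc$ isomorphism types of separable atomless Maharam algebras.
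\end{corollary}

\begin{proof}
The algebras $\bbB_{\nu^\rho}$ are separable and atomless, and they are pairwise nonisomorphic by Lemma~\ref{L.algebra}. Conversely, a separable Maharam algebra is the metric completion of a countable algebra with a submeasure, and there are only $\cc$ of these.
\end{proof}

Countably many diffuse Maharam submeasures $\psi_n$ can be handled at once. Place rescaled copies of them on disjoint clopen sets, and let $\psi$ be their sum. Each $\bbB_{\psi_n}$ is then a principal ideal of $\bbB_\psi$. So the algebras $\bbB_{\nu^\rho}$ have no atomless regular subalgebra in common with any $\bbB_{\psi_n}$, below any conditions.

Our results concern the conclusion of Fact~\ref{F.FZ} and leave its hypotheses unchanged. In particular, they do not answer Solecki's question from \cite{FZ}, whether weak distributivity can be weakened there to the density of compact sets. We have also not checked whether the estimates of \S\ref{S.lower} carry over to Talagrand's original submeasure.

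Call an atomless Maharam algebra \emph{minimal} if each of its atomless regular subalgebras contains, below some condition, a regular copy of it. The random algebra is minimal. Corollary~\ref{C.basis} says that a basis for the Maharam algebras must be large, but it does not say whether a canonical one exists.

\begin{question}
Does every atomless Maharam algebra contain, below some condition, a minimal regular subalgebra?
\end{question}

\end{document}
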